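\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\wind}{wind}\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

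\title{Zero Lyapunov Exponents and $C^1$ Approximation\\ of Surface Diffeomorphisms by Conjugates of Isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a minimal $C^1$ diffeomorphism of the two-torus that is homotopic to the identity and has only zero Lyapunov exponents is a $C^1$ limit of smooth conjugates of translations. For these maps this answers a question of Bochi and Navas, and it strengthens a $C^0$ approximation theorem of Le~Calvez. The method also applies to smooth pseudo-rotations of the sphere with arbitrary rotation number. They are always limits of conjugates of rotations with uniformly bounded derivatives, and they are $C^1$ limits if they have no uniformly shearing invariant set.
\end{abstract}

\section{From zero Lyapunov exponents to translations}

\subsection{Basic definitions}

Let $f$ be a $C^1$ diffeomorphism of a closed Riemannian surface. We say that $f$ has \emph{zero exponents} if
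$$
\lim_{n\to\pm\infty}\frac1n\,\sup_x\log\|Df^n(x)\|=0 .
$$
Equivalently, all Lyapunov exponents of all ergodic measures vanish; see \cite[\S1.2]{BN1}. We call $f$ \emph{minimal} if every orbit is dense, and \emph{transitive} if some forward orbit is dense.

Given a line $\ell_x$ tangent at $x$ and $\delta>0$, let $C_x$ be the cone of nonzero vectors that make an angle less than $\delta$ with $\ell_x$. A nonempty compact invariant set $K$ is a \emph{shear set} if, for some continuous line field $\ell$ over $K$ and some $\delta>0$,
$$
Df^n(C_x)\cap C_{f^nx}=\emptyset\quad\text{for all $x\in K$ and $n\ge1$.}
$$
For example, the whole torus is a shear set of $(x,y)\mapsto(x+\alpha,y+x)$.

The translation of $\T^2$ by a vector $c$ is denoted by $R_c$. ``Smooth'' means $C^\infty$.

\subsection{Approximation by conjugates of translations}

Our main result is:

\begin{theorem}\label{t.main}
Let $f$ be a minimal $C^1$ diffeomorphism of $\T^2$ that is homotopic to the identity and has zero exponents. Then there are smooth diffeomorphisms $h_n$ and rational vectors $c_n$ such that
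$$
h_n\circ R_{c_n}\circ h_n^{-1}\to f\quad\text{in the $C^1$ topology.}
$$
\end{theorem}

Thus one $C^1$-small perturbation closes all the orbits of $f$, with the same period. There is no arithmetic hypothesis, and $f$ need not preserve area. The homotopy condition is clearly necessary.

\begin{corollary}\label{c.main}
\begin{enumerate}
\item Every minimal area-preserving $C^2$ diffeomorphism of $\T^2$ homotopic to the identity is a $C^1$ limit of smooth conjugates of translations.
\item The smooth conjugates of translations have the same $C^1$ closure as the minimal diffeomorphisms with zero exponents that are homotopic to the identity.
\end{enumerate}
\end{corollary}

Indeed, in (a) a nonzero exponent would give a hyperbolic measure, and hence periodic points by Katok's theorem \cite{Ka}. For (b), note that minimal translations are dense among translations.

\medskip

Bochi and Navas \cite{BN1} proved that a matrix cocycle with zero exponents is a limit of cocycles conjugate to isometric ones. In \cite[\S1.5]{BN2} they asked for the nonlinear counterpart, that is, for conditions under which a diffeomorphism with zero exponents can be approximated by conjugates of isometries. The difficulty is that the cocycle can no longer be perturbed independently of the base. The $C^1$ answer was known in dimension one \cite{BG,Na}.

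In dimension two, Le~Calvez \cite{L1} proved that every minimal $C^1$ diffeomorphism of $\T^2$ homotopic to the identity is a $C^0$ limit of periodic diffeomorphisms. In the opposite direction, limits of conjugates of translations are the classical source of exotic minimal maps \cite{AK,FH}. Theorem~\ref{t.main} says that, in the $C^1$ topology, all examples with zero exponents in this homotopy class are such limits.

We deduce Theorem~\ref{t.main} from the next statement. Its first part strengthens Le~Calvez's theorem without any assumption on the exponents.

\begin{theorem}\label{t.torus}
Let $f$ be a transitive $C^1$ diffeomorphism of $\T^2$ that is homotopic to the identity and has no periodic points. Then:
\begin{enumerate}
\item $f$ is the uniform limit of smooth conjugates $g_n$ of rational translations such that $\sup_n\|Dg_n^{\pm1}\|_\infty<\infty$.
\item If $f$ has zero exponents and no shear set, then the $g_n$ can be chosen to converge to $f$ in the $C^1$ topology.
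\end{enumerate}
\end{theorem}

As in the work of Le~Calvez \cite{L1,L2} and Bramham \cite{Br}, the maps $g_n$ come from families of surfaces transverse to the suspension flow. Following Bramham, we obtain these surfaces from a Floer equation. What is new is the control of derivatives. Every orbit crosses each surface at most once, and this univalence survives when the equation is rescaled around an orbit. A Liouville theorem (\S\ref{ss.liouville}) then describes the limiting derivative, up to an error caused by square-integrable solutions of the variational equation. This error is made small by a weight (\S\ref{ss.weight}), which takes the place of the Lyapunov norm of \cite{BN1}.

\subsection{Preliminaries}\label{ss.prelim}

Write $\T^2=\C/\Lambda$ with $\Lambda=\Z+i\Z$, and put $a\wedge b=\im(\bar ab)$. For a nowhere vanishing function on $\R$ or $\R^2$, $\arg$ denotes a continuous determination of the argument. The oscillation $\osc$ of a real function is its supremum minus its infimum.

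Let $f$ be homotopic to the identity. There is a $C^1$ vector field $X(t,z)$ on $\C$, $1$-periodic in $t$ and $\Lambda$-periodic in $z$, whose flow $\phi_t$ from time $0$ is such that $\phi_1$ lifts $f$. To get it, take a smooth isotopy from the identity to a smooth approximation of $f$, and continue along a straight segment.

Let $\omega\cdot t$ denote the flow of $\partial_t+X$ on $\Omega=\R/\Z\times\T^2$, and let $A$ be the traceless part of $D_zX$. The nonzero solutions of
$$
\psi'(t)=A(\omega\cdot t)\,\psi(t)
$$
are called \emph{Jacobi fields} along $\omega$. The fundamental solution is denoted by $T_t(\omega)\in\mathrm{SL}(2,\R)$. Thus $T_n(0,z)$ is a positive multiple of $Df^n(z)$. Two Jacobi fields are parallel either always or never, so $\osc\arg(\psi_1/\psi_2)\le\pi$.

We use the following classical facts; see \cite{AIM,BeN}. Subscripts $s$, $t$ on functions of $\zeta=(s,t)$ denote partial derivatives. For an embedding $\Theta$ put
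$$
d(\Theta)=\min_{|\zeta|=1/2}|\Theta(\zeta)-\Theta(0)| .
$$

\begin{proposition}\label{p.facts}
Let $v\in W^{1,2}_{\mathrm{loc}}$ be a complex function on a plane domain, and let $\beta$ be a measurable function lying between two positive constants.
\begin{enumerate}
\item If $|v_t-i\beta v_s|\le K(1+|v|)$ on a disc, then an $L^2$ bound on $v$ gives $W^{1,2}$ and H\"older bounds on smaller discs. If $|v_t-i\beta v_s|\le K$, then a bound on $\|\nabla v\|_{L^2}$, or on $\osc\im v$, gives such bounds for $v$ minus a constant.
\item If $|v_t-i\beta v_s|\le K|v|$ and $v\not\equiv0$, then the zeros of $v$ are isolated and have positive index. In particular they \emph{persist}: every continuous function sufficiently close to $v$ near such a zero also has a zero there.
\item If $\Theta$ is a $K$-quasiconformal embedding of $\{|\zeta|<2r\}$ into $\C$, with $r\ge1$, then $|\Theta-\Theta(0)|\le C(K,r)\,d(\Theta)$ on $\{|\zeta|\le r\}$. The embeddings with $\Theta(0)=0$ and $d(\Theta)=1$ form a compact family.
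\end{enumerate}
\end{proposition}

\subsection{A weight adapted to the cocycle}\label{ss.weight}

This is the only place where the exponents are used.

\begin{lemma}\label{l.weight}
If $f$ has zero exponents, then for every $\epsilon>0$ there is a smooth function $\beta>0$ on $\Omega$ such that, for every $\omega$, every Jacobi field $\psi$ along $\omega$, and both signs,
\begin{equation}\label{e.weight}
\beta(\omega)\,|\psi(0)|^2\le 3\epsilon\int_0^\infty\beta(\omega\cdot(\pm t))\,|\psi(\pm t)|^2\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta=\epsilon/8$. For a continuous function $\beta>0$ define
$$
\Sigma_\pm(\omega)=\int_0^\infty e^{-\eta t}\beta(\omega\cdot(\pm t))\,T_{\pm t}^*T_{\pm t}\,dt,
\qquad b=\tr\Sigma_+^{-1}+\tr\Sigma_-^{-1}.
$$
The integrals converge uniformly, by subexponential growth. Along an orbit,
$$
T_t^*\,\Sigma_+(\omega\cdot t)\,T_t=\int_t^\infty e^{-\eta(\tau-t)}\beta\,T_\tau^*T_\tau\,d\tau .
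$$
Since $\det T_t=1$, this gives $(\log\det\Sigma_+)'=2\eta-\beta\tr\Sigma_+^{-1}$. Together with the analogous formula for $\Sigma_-$, we get
\begin{equation}\label{e.Q}
Q'=\beta b-\epsilon/2,\quad\text{where } Q=\log\det\Sigma_--\log\det\Sigma_+ .
\end{equation}

The map $\beta\mapsto1/b$ is increasing and homogeneous of degree one. Hence, for $0<\theta<1$, the map $\beta\mapsto\min\{1,(\epsilon/b)^\theta\}$ is a $\theta$-contraction for the complete metric $\sup|\log\beta_1-\log\beta_2|$. Let $\beta$ be its fixed point. The constants $C$, $t_0$, $\kappa$ below do not depend on $\theta$.

On the closed set $Z=\{b\le\epsilon\}$ we have $\epsilon^{-1}I\le\Sigma_\pm\le CI$. So $Q$ is bounded on $Z$ independently of $\theta$. Outside $Z$,
$$
\beta b=\epsilon\,(b/\epsilon)^{1-\theta}\ge\epsilon ,
$$
and so $Q'\ge\epsilon/2$ by \eqref{e.Q}. Since $Q$ is continuous on $\Omega$, no half-orbit avoids $Z$. The bound on $Z$ then shows that every excursion outside $Z$ lasts at most some time $t_0$.

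Thus every $\omega$ has $\omega\cdot t\in Z$ for some $t\in[0,t_0]$, and
$$
\Sigma_+(\omega)\ge e^{-\eta t}\,T_t^*\Sigma_+(\omega\cdot t)T_t\ge\kappa I
$$
for some $\kappa>0$. The same holds for $\Sigma_-$, so $b\le4/\kappa$. For $\theta$ close to $1$ we conclude that $\beta b\le2\epsilon$ everywhere. Hence $\beta I\le2\epsilon\Sigma_\pm$, and every function sufficiently close to $\beta$ satisfies \eqref{e.weight}.
\end{proof}

\subsection{A Liouville theorem}\label{ss.liouville}

Fix any smooth $\beta>0$ on $\Omega$. For $\omega\in\Omega$, consider the real-linear equation
\begin{equation}\label{e.lin}
v_t-i\beta(\omega\cdot t)\,v_s=A(\omega\cdot t)\,v,\qquad v\colon\R^2\to\C .
\end{equation}
Its coefficients do not depend on $s$. By Proposition~\ref{p.facts}(a), applied to difference quotients, all $s$-derivatives of a solution are solutions, and locally uniform convergence of solutions implies that of their $s$-derivatives. The nonzero solutions independent of $s$ are the Jacobi fields.

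A solution $w$ is \emph{univalent} if $w_s$ vanishes nowhere and $\Theta=T_t^{-1}w$ is injective. Adding a Jacobi field preserves univalence. Since
\begin{equation}\label{e.theta}
\Theta_s=T_t^{-1}w_s,\qquad\Theta_t=T_t^{-1}(i\beta w_s),
\end{equation}
the map $\Theta$ has Jacobian $\beta|w_s|^2$. It is quasiconformal on each strip $|t|\le r$, with a constant independent of $\omega$ and $w$.

\begin{theorem}\label{t.liouville}
Assume that $f$ has no shear set. Let $w$ be a univalent solution of \eqref{e.lin}, and let $v$ be a nowhere vanishing solution with $\osc\arg(v/w_s)\le\pi$. Then $v_{ss}\equiv0$. If $\beta$ satisfies \eqref{e.weight}, then $\beta|v_s|\le3\epsilon|v|$ everywhere.
\end{theorem}

We need two lemmas. The first explains the role of shear sets.

\begin{lemma}\label{l.shear}
Suppose that \eqref{e.lin} has a nonzero solution $e^{Es}\xi(t)$, with $E\in\R\smallsetminus\{0\}$, such that $\arg(\xi/\psi)$ is bounded for some Jacobi field $\psi$. Then $f$ has a shear set.
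\end{lemma}

\begin{proof}
The function $\xi$ solves $\xi'=(A+iE\beta)\xi$. After adding $2\pi$, the bound on $\osc\arg(\xi/\psi)$ holds for all nonzero solutions $\xi$ of this equation and all Jacobi fields $\psi$. It therefore holds along every point of a minimal set $K$ in the orbit closure of $\omega$. The differential equation for $\arg\xi$ is monotone in $E$. So the oscillation is also bounded for all parameters between $0$ and $E$, and these parameters all have the same rotation number over $K$.

We use a theorem of Johnson and Nerurkar \cite{JN}: for such a family with $\beta>0$ over a minimal flow, if the rotation number is constant on an open interval, then the system is uniformly hyperbolic at every parameter in that interval. Let $\ell$ be the unstable line field over $K$ for the parameter $E/2$. The angle $\vartheta$ from $\ell$ to a Jacobi field is bounded in time, and satisfies
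$$
\vartheta'=-E\beta/2+O(|\sin\vartheta|).
$$
So Jacobi fields cross $\ell$ transversally, always in the same direction. Moreover, there is $\delta>0$ such that a Jacobi field at angle less than $\delta$ from $\ell$ crosses $\ell$ at most $1/3$ of a time unit earlier or later.

Suppose that a Jacobi field crosses $\ell$ twice along some orbit segment. The same then happens along all nearby segments. Since Jacobi lines cannot cross each other, every Jacobi field crosses $\ell$ at least once along each such segment. By recurrence $\vartheta$ is unbounded, a contradiction.

Hence no Jacobi field is $\delta$-close to $\ell$ at two times that differ by at least $1$. So $K\cap\{t=0\}$ is a shear set.
\end{proof}

Let $\cC$ be a set of pairs $(\omega,v)$, where $v$ is a nowhere vanishing solution of \eqref{e.lin}. We call $\cC$ \emph{admissible} if:
\begin{itemize}
\item it is invariant under multiplication of $v$ by nonzero real numbers, and under the translations $(\omega,v)\mapsto(\omega\cdot t_0,\,v(s_0+\cdot,t_0+\cdot))$;
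\item its members with $|v(0)|=1$ form a compact set for locally uniform convergence.
\end{itemize}
The second lemma is a sliding argument, with persistence of zeros in place of the maximum principle.

\begin{lemma}\label{l.sliding}
Let $\cC$ be admissible, and suppose that no member satisfies either of the identities
\begin{align}
v_s&\equiv Ev &&\text{with } E\in\R\smallsetminus\{0\},\label{e.exp}\\
v(s+\sigma,t)&\equiv\lambda v(s,t)&&\text{with }\sigma>0>\lambda.\label{e.spiral}
\end{align}
Then, for every member, $v_s/v$ takes no nonzero real value. Moreover, either $v$ is a Jacobi field, or there is a Jacobi field $\psi$ such that $\psi\wedge v$ vanishes nowhere.
\end{lemma}

\begin{proof}
The real values of the functions $v_s/v$, over all members, form a compact set. If it contains a nonzero number, then its maximum or its minimum is some $E\ne0$. For some member, the solution $v_s-Ev$ has a zero, and by hypothesis it is not identically zero. By persistence, $v_s-E'v$ has a zero for all $E'$ near $E$. This contradicts the choice of $E$, and proves the first assertion.

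Next, suppose that $v(s+\sigma,t)/v(s,t)$ is a negative number $\lambda$ for some member, some point and some $\sigma>0$. By compactness there is a least such $\sigma$. The solution $v(\cdot+\sigma,\cdot)-\lambda v$ has a zero and is not identically zero. This zero persists when $\sigma$ is decreased, a contradiction. Hence $\arg v$ has oscillation at most $\pi$ on every line $t=\mathrm{const}$.

Now let $v_s\not\equiv0$. Then $v_s$ has no zeros, because a zero would persist for $v_s-Ev$ with $E\neq0$ small. So $\partial_s\arg v=\im(v_s/v)$ vanishes nowhere, and $\arg v(s,t)$ converges strictly monotonically to some $\vartheta(t)$ as $s\to+\infty$. Let $\psi$ be a limit of normalized translates $v(s_k+\cdot,\cdot)$ with $s_k\to+\infty$. It is a member with argument $\vartheta(t)$. Thus $\psi_s/\psi$ is real, hence zero, and $\psi$ is a Jacobi field. Finally, $0<|\vartheta(t)-\arg v(s,t)|<\pi$ everywhere.
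\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.liouville}]
\emph{Step 1: the derivative of a univalent solution.}
Let $\cC_1$ be the set of all pairs $(\omega,w_s)$ with $w$ univalent. Univalent solutions with $w(0)=0$ and $d(\Theta)=1$ form a compact set. Indeed, by Proposition~\ref{p.facts}(c) a limit has injective $\Theta$; so its $s$-derivative is not identically zero, and by persistence it has no zeros. It follows that $\cC_1$ is admissible. Let us check the hypothesis of Lemma~\ref{l.sliding}.

Suppose that $w_s$ satisfies \eqref{e.exp}. Subtracting a solution independent of $s$, we may assume that $w=e^{Es}\xi(t)$. By \eqref{e.theta}, $\arg(T_t^{-1}\xi)$ is strictly monotone. Since $\Theta=e^{Es}T_t^{-1}\xi$ is injective, this argument never completes a turn. So $\xi$ is parallel to a given Jacobi field only finitely many times. Lemma~\ref{l.shear} gives a shear set, a contradiction.

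Suppose that $w_s$ satisfies \eqref{e.spiral}. Then $w(\cdot+\sigma,\cdot)-\lambda w$ is a solution independent of $s$. Subtracting a multiple of it from $w$, we may assume that
$$
\Theta(s+\sigma,t)=\lambda\Theta(s,t).
$$
By injectivity, $\lambda\ne-1$ and $\Theta$ omits $0$. Moreover, $\Theta$ maps $[0,\sigma)\times\R$ injectively into the torus $\C^*/\lambda^\Z$, which has finite area for the metric $|dz|/|z|$. Therefore
\begin{equation}\label{e.area}
\int_\R\int_0^\sigma\frac{\beta|w_s|^2}{|\Theta|^2}\,ds\,dt<\infty .
\end{equation}
On the other hand, $(\lambda-1)w(s,t)=\int_s^{s+\sigma}w_s$. Admissibility then gives $|w|\le C|w_s|$ everywhere. Since $\lambda<0$, for every $t$ we have
$$
\pi\le\int_0^\sigma|\partial_s\arg\Theta|\,ds
=\int_0^\sigma\frac{|w\wedge w_s|}{|\Theta|^2}\,ds
\le C\int_0^\sigma\frac{|w_s|^2}{|\Theta|^2}\,ds .
$$
This contradicts \eqref{e.area}.

So Lemma~\ref{l.sliding} applies. For every univalent $w$ it gives a Jacobi field $\psi$ with $\osc\arg(w_s/\psi)\le\pi$.

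\medskip
\emph{Step 2: the solution $v$.}
Let $\cC_2$ be the set of pairs $(\omega,v)$ such that $v$ vanishes nowhere and $\osc\arg(v/\psi)\le3\pi$ for every Jacobi field $\psi$. By Step~1, it contains the solution $v$ in the statement. It is admissible, by Proposition~\ref{p.facts}(a) applied to $\log(v/\psi)$. Identity \eqref{e.spiral} is impossible in $\cC_2$ because it makes the argument unbounded, and \eqref{e.exp} is excluded by Lemma~\ref{l.shear}. So Lemma~\ref{l.sliding} applies again.

We may assume that $v_s\not\equiv0$. Take a Jacobi field $\psi$ such that $\psi\wedge v$ vanishes nowhere. Then $v-\tau\psi$ belongs to $\cC_2$ for every $\tau\in\R$. If $v_s$ were not parallel to $\psi$ at some point, then $v_s/(v-\tau\psi)$ would be real and nonzero there for a suitable $\tau$. This is impossible, so $v_s/\psi$ is real everywhere.

Multiply $\psi$ by a real constant so that $v_s-\psi$ has a zero. This solution is everywhere parallel to $\psi$, so the zero cannot have positive index. Hence $v_s\equiv\psi$, and $v_{ss}\equiv0$.

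The function $k=\psi\wedge v$ depends only on $t$ and never vanishes. Since $A$ is traceless, $k'=\beta|\psi|^2$. According to the sign of $k$, it follows that $|k(t)|$ is at least $\int_{-\infty}^t\beta|\psi|^2$ or at least $\int_t^{\infty}\beta|\psi|^2$. Now \eqref{e.weight} gives
$$
\beta|\psi|^2\le3\epsilon|k|\le3\epsilon|\psi|\,|v| ,
$$
which is the desired estimate.
\end{proof}

\subsection{Periodic maps from the Floer equation}\label{ss.floer}

Assume from now on that $f$ has no periodic points. Fix a smooth $\beta>0$, a vector $p\in\Lambda$ and an integer $q\ge1$. Put $c=p/q$ and $G=\phi_q-p$. Then $G$ is a diffeomorphism of $\C$ without fixed points. We study the equation
\begin{equation}\label{e.floer}
u_t-i\beta(t,u)\,u_s=X(t,u),\qquad u(s,t+q)=u(s,t)+p .
\end{equation}
Its linearization along $u$ is
\begin{equation}\label{e.var}
v_t-i\beta(t,u)\,v_s=D_zX(t,u)\,v+i\,\big(D_z\beta(t,u)\,v\big)\,u_s .
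\end{equation}
Proposition~\ref{p.facts}(b) applies to solutions of \eqref{e.var}. It also applies to the difference of two $C^1$ solutions of the differential equation in \eqref{e.floer}. Note that the orbits $\phi_t(z)$ are such solutions.

By Proposition~\ref{p.facts}(a) and the Schauder and Calder\'on--Zygmund estimates, a local bound on the diameter of the image of $u$, or on $\|\nabla u\|_{L^2}$, gives interior H\"older and $W^{1,2}$ bounds on $\nabla u$. These do not depend on $p$, $q$. In particular, $u_s$ solves \eqref{e.var}.

\medskip

We first truncate the equation. Let $X_N$ be smooth periodic vector fields converging to $X$ in $C^1$. Let $\chi_N(s)\in[0,1]$ be smooth, compactly supported and equal to $1$ on $[-N,N]$, with $|\chi_N'|\le1$. The \emph{truncated equation} is \eqref{e.floer} with $\beta$ and $X$ replaced by
$$
1+\chi_N(\beta-1)\quad\text{and}\quad c+\chi_N(X_N-c),
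$$
and with the requirement that $u-ct$ be bounded. For large $|s|$, the function $u-ct$ is then holomorphic in $s+it$. So it extends to the sphere $S=(\R\times\R/q\Z)\cup\{\pm\infty\}$.

The next lemma is a variant of constructions of Gromov \cite{Gr} and Chirka (see \cite{CR}).

\begin{lemma}\label{l.exist}
For each $a\in\C$, the truncated equation has a unique solution $u^a$ with $u^a-ct\to a$ as $s\to-\infty$. It depends smoothly on $a$. For each $\zeta$, the map $a\mapsto u^a(\zeta)$ is a diffeomorphism of $\C$.
\end{lemma}

\begin{proof}
The indices of the zeros of a complex function on $S$ add up to zero. So the difference of two distinct solutions has no zero on $S$, and neither does a nontrivial solution of the linearized equation. The linearized operator is a real-linear Cauchy--Riemann operator on the trivial line bundle over a sphere, so it has index $2$ \cite[Thm.~C.1.10]{MS}. Evaluation at any point is injective on its kernel. Hence the operator is onto, and each evaluation is an isomorphism from the kernel to $\C$.

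Replace $\chi_N$ by $\tau\chi_N$, with $\tau\in[0,1]$. By the implicit function theorem, the set of $(\tau,a)$ for which a solution exists is open, and the solution depends smoothly on $(\tau,a)$. This set contains $\{0\}\times\C$.

The Jacobian of $u-ct$ has integral zero on $S$. By the equation, it is at least $C^{-1}|\nabla(u-ct)|^2-C\chi_N$. This bounds the Dirichlet integral uniformly in $(\tau,a)$. Elliptic estimates then bound $u^a-ct-a$ and all its derivatives. So the set is closed as well. Finally, $a\mapsto u^a(\zeta)$ is a local diffeomorphism at bounded distance from the identity, hence a diffeomorphism.
\end{proof}

By uniqueness, $u^{a+m}=u^a+m$ for $m\in\Lambda$, and $u^{a+c}(s,t)=u^a(s,t+1)$. So $h(a)=u^a(0,0)$ induces a smooth diffeomorphism of the torus. The map $g=h\circ R_c\circ h^{-1}$ satisfies
\begin{equation}\label{e.g}
g\big(u^a(0,0)\big)=u^a(0,1),\qquad Dg\cdot v(0,0)=v(0,1),
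\end{equation}
where $v$ is any directional derivative of $u^a$ with respect to $a$. We normalize $v$ by $|v(0,0)|=1$.

\begin{lemma}\label{l.bounds}
The functions $u^a-ct$ and $\log v$ have H\"older seminorms on the sets $[s_0,s_0+1]\times\R/q\Z$ that are bounded independently of $N$, $a$, $v$ and $s_0$. The same is true of the H\"older norms of $\nabla u^a$.
\end{lemma}

\begin{proof}
Let $y$ be a smooth function on $S$ with $|y_t-i\tilde\beta y_s|\le K$, where $\tilde\beta$ is the truncated weight. Let $e(r)$ be the Dirichlet integral of $y$ over $|s-s_0|\le r$. The Jacobian of $y$ is at least $C^{-1}|\nabla y|^2-C$. By Stokes' formula and the isoperimetric inequality, its integral over this region is at most $Ce'(r)$. Here the constants may depend on $K$ and $q$.

Thus $e(r)\le C\,(r+e'(r))$. Since $e$ is bounded, integrating this inequality from $2$ to $\infty$ gives $e(2)\le C'$. Proposition~\ref{p.facts}(a) then gives the H\"older bound.

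Apply this first to $y=u^a-ct$, which also bounds $\nabla u^a$. Then apply it to $y=\log v$, which is single-valued because $v$ has no zeros on $S$.
\end{proof}

Let $N\to\infty$, with $u^a(0,0)$ in a bounded set. Along subsequences, $u^a$ converges in $C^1_{\mathrm{loc}}$ and $v$ converges locally uniformly. We call the limits $(u,v)$ \emph{limit pairs}.

Let $\cM$ be the set of all $C^1$ solutions of \eqref{e.floer} whose gradient obeys the supremum bound given by Lemma~\ref{l.bounds}. It is invariant under translations in $s$, and compact modulo $\Lambda$. For $u\in\cM$ put
$$
\Theta^u(s,t)=\phi_t^{-1}(u(s,t)),\qquad\text{so that}\quad\Theta^u(s,t+q)=G^{-1}\,\Theta^u(s,t).
$$

\begin{proposition}\label{p.leaves}
\begin{enumerate}
\item For every $u\in\cM$, the derivative $u_s$ vanishes nowhere and $\Theta^u\colon\R^2\to\C$ is injective.
\item For every limit pair $(u,v)$, we have $\osc\arg(v/u_s)\le\pi$.
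\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: $|u(s,0)|\to\infty$ as $s\to\pm\infty$.}
Otherwise, the translates $u(s_k+\cdot,\cdot)$ converge to some $u^+\in\cM$, say with $s_k\to+\infty$. For each $z$, the function $u-\phi_t(z)$ is not identically zero, since $G$ has no fixed point. So all preimages under $\Theta^u$ have positive index, and likewise for $\Theta^{u^+}$. In particular, both maps are open.

Let $J$ be the arc $\Theta^{u^+}(\{0\}\times[0,q])$. Let $\Gamma_{kl}$ be the path $u([s_k,s_l]\times\{0\})$, closed up by a straight segment. Choose $z\in\Theta^{u^+}((0,1)\times(0,q))$ whose $G$-orbit avoids $J$ and all the $\Gamma_{kl}$; this is possible because these curves have measure zero. By Brouwer's theorem (see \cite{F1}), $G^jz\to\infty$ as $j\to\pm\infty$. So the orbit avoids a neighborhood $U$ of $J$.

For large $k$ and $s_l>s_k+1$, consider the rectangle $P=[s_k,s_l]\times[0,q]$. The cycle $\Theta^u(\partial P)$ equals $\Gamma_{kl}-G^{-1}\Gamma_{kl}$, up to a loop contractible in $U$. Thus
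$$
\deg(\Theta^u,P,G^jz)=\wind(\Gamma_{kl},G^jz)-\wind(\Gamma_{kl},G^{j+1}z).
$$
The sum over $j\in\Z$ is zero. But all terms are nonnegative, and the term $j=0$ is positive by persistence. This is a contradiction.

\medskip
\emph{Step 2: a remark on winding numbers.}
Let $y\not\equiv0$ be a function on $\R\times\R/q\Z$ with $|y_t-i\beta(t,u)y_s|\le K|y|$. The winding number of the loop $y(s,\cdot)$ about $0$ is defined off a discrete set of $s$. It is nondecreasing, and it increases across every zero.

Suppose that, as $s$ tends to one end, the translates of $y$ are precompact and do not accumulate on the zero function. Any limit satisfies an inequality of the same kind, so it has a circle free of zeros. Hence the winding number of $y$ is bounded near that end, and so eventually constant. It follows that $y$ has no zeros near that end. By persistence, \emph{every limit has no zeros, and its winding number is the eventual winding number of $y$.}

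\medskip
\emph{Step 3: proof of \textup{(a)}.}
Let $y^\sigma=(u(\cdot+\sigma,\cdot)-u)/\sigma$ for $\sigma>0$, and $y^0=u_s$. By Step~1, these functions are not identically zero for any element of $\cM$. So Step~2 applies to them.

Let $u^+$ be a limit, modulo $\Lambda$, of translates of $u$ towards one end. None of the functions $y^\sigma$ associated with $u^+$ has a zero. Their winding number is therefore independent of $\sigma\ge0$, and by Step~1 it vanishes for large $\sigma$. So the functions $y^\sigma$ associated with $u$ have winding number zero at both ends. Consequently they have no zeros at all.

Thus $(s,t)\mapsto(t,u(s,t))$ is a proper embedding of a plane into $\R\times\C$. Its image separates $\R\times\C$. It is transverse to $\partial_t+X$, because $u_t-X=i\beta u_s$. So every orbit meets it at most once, which means that $\Theta^u$ is injective.

\medskip
\emph{Step 4: proof of \textup{(b)}.}
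By (a) and compactness, $|u_s|$ is bounded below. So $\rho=v/u_s$ has a single-valued, uniformly continuous logarithm on the cylinder. For $\tau\in\R$, the function $\rho-\tau$ is a quotient of two solutions of \eqref{e.var}. Hence it satisfies the inequality in Step~2. It suffices to show that if $\rho$ is not constant, then it takes no real value.

Suppose it does. By persistence, it takes all values $\tau$ in some interval. For each of them, the eventual winding number of $\rho-\tau$ is nonzero (possibly infinite) at one of the ends. Choose two values $\tau_1\ne\tau_2$ for which this happens at the same end.

Near that end, the loops $\rho(s,\cdot)$ wind about $\tau_1$ and $\tau_2$, but not about $0$. So they meet the circle $|z|=|\tau_1|$, and the translates of $\rho$ are precompact. No limit is constant, since it would have to equal both $\tau_1$ and $\tau_2$. By Step~2, a limit omits every real value and yet winds about $\tau_1$. This is absurd.
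\end{proof}

\subsection{Proofs of Theorems~\ref{t.main} and \ref{t.torus}}\label{ss.proofs}

Formula \eqref{e.theta} holds for $\Theta^u$, with $D\phi_t$ in place of $T_t$ and $u$ in place of $w$. So $\Theta^u$ is a quasiconformal embedding on each strip $|t|\le r$, with a constant independent of $p$, $q$ and $u$. Write $d(u)=d(\Theta^u)$. We now let $(p,q)$ vary, keeping $\beta$ fixed.

\begin{lemma}\label{l.blowup}
Let $u^n$ belong to the set $\cM$ associated with $(p_n,q_n)$, and suppose that $d(u^n)\to0$. Then $u^n-\phi_t(u^n(0))$ and $u^n_s$ tend to zero locally uniformly.

Suppose moreover that $(u^n,v^n)$ are limit pairs. Then, along a subsequence, the points $(0,u^n(0))$ converge to some $\omega\in\Omega$, and $v^n$ converges locally uniformly to a nowhere vanishing solution of
\begin{equation}\label{e.limit}
v_t-i\beta(\omega\cdot t)\,v_s=D_zX(\omega\cdot t)\,v .
\end{equation}
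If $f$ has no shear set and $\beta$ satisfies \eqref{e.weight}, then $\beta|v_s|\le3\epsilon|v|$.
\end{lemma}

\begin{proof}
Put $d_n=d(u^n)$. By Proposition~\ref{p.facts}(c), every subsequence has a further one along which $(\Theta^{u^n}-u^n(0))/d_n$ converges to an embedding $\Theta$. We may also assume that $(0,u^n(0))\to\omega$. Then $(u^n-\phi_t(u^n(0)))/d_n$ converges to $w=D\phi_t\cdot\Theta$, where $D\phi_t$ is taken along the orbit of $\omega$. Together with the interior estimates for \eqref{e.floer}, this proves the first assertion.

Consequently, the coefficients of \eqref{e.var} along $u^n$ converge to those of \eqref{e.limit}, and $w$ solves \eqref{e.limit}. By quasiconformality, the solutions $u^n_s/d_n$ of \eqref{e.var} are bounded in $L^2_{\mathrm{loc}}$. So they converge locally uniformly to $w_s$. Since $w_s\not\equiv0$, persistence shows that $w_s$ has no zeros.

By Proposition~\ref{p.leaves}(b), we may apply Proposition~\ref{p.facts}(a) to $\log(v^n/u^n_s)$. Hence a subsequence of $v^n$ converges to a nowhere vanishing solution $v$ of \eqref{e.limit}, with $\osc\arg(v/w_s)\le\pi$.

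Multiplication by $(\det D\phi_t)^{-1/2}$ turns \eqref{e.limit} into \eqref{e.lin}, and $w$ into a univalent solution. The last assertion now follows from Theorem~\ref{t.liouville}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.torus}]
Let $x\in\C$ project to a point with dense forward orbit. Choose $(p_n,q_n)$ so that the maps $G_n=\phi_{q_n}-p_n$ satisfy $G_n(x)\to x$. We claim that, for every fixed $\beta$,
\begin{equation}\label{e.small}
\sup\{d(u):(u,v)\text{ is a limit pair for }(p_n,q_n)\}\to0 .
\end{equation}

Let $u$ be a limit of truncated solutions. Passing to a subsequence, we may assume that the truncated solutions taking the value $x$ at the origin converge to some $\hat u\in\cM$. Distinct truncated solutions never meet. So, by persistence, each translate $\hat u(s,t+k)+m$, with $k\in\Z$ and $m\in\Lambda$, either equals $u$ or differs from it at every point.

Since $G_n(x)=\Theta^{\hat u}(0,-q_n)$ and $\Theta^{\hat u}$ is injective, we have $d(\hat u)\le|G_n(x)-x|$. Given $\delta>0$, choose $k_0$ so that the points $\phi_k(x)+m$, with $0\le k\le k_0$ and $m\in\Lambda$, are $\delta$-dense in $\C$. Let $y$ be one of them within $\delta$ of $u(0)$, and let $\tilde u$ be the corresponding translate of $\hat u$.

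By Proposition~\ref{p.facts}(c), if $n$ is large in terms of $\delta$ only, then $|\Theta^{\tilde u}-y|<\delta$ on $\{|\zeta|\le1/2\}$. If $d(u)>3\delta$, then $\Theta^u-\Theta^{\tilde u}$ has winding number one on the boundary of this disc. So $u-\tilde u$ has a zero without vanishing identically, a contradiction. This proves \eqref{e.small}.

\medskip

For each $n$, consider the quadruples $(z,e,g(z),Dg(z)e)$, where $z\in\T^2$, $|e|=1$ and $g$ is the map in \eqref{e.g}. By Lemma~\ref{l.bounds}, we can take $N$ so large that each of them lies within $1/n$ of
$$
\big(u(0,0),\,v(0,0),\,u(0,1),\,v(0,1)\big)
$$
for some limit pair $(u,v)$. Let $g_n$ be the resulting map. It is a smooth conjugate of $R_{p_n/q_n}$.

Take any points $z_n$ and unit vectors $e_n$. By \eqref{e.small} and Lemma~\ref{l.blowup}, along a subsequence,
$$
\big(z_n,\,e_n,\,g_n(z_n),\,Dg_n(z_n)e_n\big)\to\big(z,\,v(0,0),\,f(z),\,v(0,1)\big),
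$$
where $v$ is a nowhere vanishing solution of \eqref{e.limit}. Hence $g_n\to f$ uniformly, and $|Dg_n(z)e|$ is uniformly bounded away from $0$ and $\infty$. With $\beta\equiv1$, this proves~(a).

For (b), let $0<\epsilon<1$ and take $\beta$ from Lemma~\ref{l.weight}. By Lemma~\ref{l.blowup}, $|v_t-D_zX\,v|\le3\epsilon|v|$ on the line $s=0$. Gronwall's inequality gives
$$
|v(0,1)-Df(z)\,v(0,0)|\le C\epsilon ,
$$
where $C$ depends only on $X$. Thus $\limsup_n\|Dg_n-Df\|_\infty\le C\epsilon$. Since $\epsilon$ is arbitrary, (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Theorem~\ref{t.torus}, it suffices to show that $f$ has no shear set. By minimality, such a set would be the whole torus.

Lift $f$ to $\C/2\Lambda$, where the line field $\ell$ can be oriented. The deck translates of a minimal set of the lift cover this torus, so every point is recurrent. There is an immersed closed $C^1$ curve $\gamma$ whose tangent stays within angle $\delta/2$ of the oriented field $\ell$. Indeed, it suffices to close up a recurrent orbit of a smooth vector field nearly tangent to $\ell$.

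For $n\ge1$, the tangent of $f^n(\gamma)$ stays at angle at least $\delta$ from $\ell$, and so it remains on one side of $\ell$. Thus all intersections of $f^n(\gamma)$ with $\gamma$ are transverse and have the same sign. The two curves are homologous, so they must be disjoint. But the angle bounds do not depend on $n$. They force the curves to cross as soon as a point of $\gamma$ returns close enough to itself. This is a contradiction.
\end{proof}

\begin{remark}
The conjugacies $h_n$ need not preserve area, even when $f$ does. Also, the proof gives no information on $h_n^{-1}fh_n$. So it yields the analogue of the perturbation statement of \cite{BN1}, and leaves open the analogue of the almost reduction statement.
\end{remark}

\section{Pseudo-rotations of the sphere}

\subsection{Approximation by conjugates of rotations}

A \emph{pseudo-rotation} is a smooth diffeomorphism of $S^2$ that preserves area and orientation and has exactly two periodic points.

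\begin{theorem}\label{t.sphere}
Let $f$ be a pseudo-rotation of $S^2$. Then:
\begin{enumerate}
\item $f$ is the uniform limit of smooth conjugates $g_n$ of rational rotations such that $\sup_n\|Dg_n^{\pm1}\|_\infty<\infty$. In particular, $g_n\to f$ in every H\"older topology of exponent less than $1$.
\item If $f$ has no shear set, then the $g_n$ can be chosen to converge to $f$ in the $C^1$ topology.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c.sphere}
A pseudo-rotation $f$ is a $C^1$ limit of smooth conjugates of rotations in each of the following cases:
\begin{itemize}
\item its only minimal sets are the fixed points, as happens when its only ergodic measures are the area and two Dirac masses;
\item $\sum_{n\ge1}\|Df^n\|_\infty^{-2}=\infty$.
\end{itemize}
\end{corollary}

Katok asked whether conservative systems of zero entropy in low dimensions are limits of integrable ones. In response, Bramham \cite{Br} proved that smooth pseudo-rotations of the disc are $C^0$ limits of conjugates of rotations; see also \cite{L2}. On the annulus, Bramham and Zhang \cite{BZ} obtained area-preserving $C^\infty$ approximations for a residual set of Liouville rotation numbers. They report that Avila and Krikorian have announced the same for all non-Brjuno numbers. Theorem~\ref{t.sphere} controls first derivatives with no condition on the rotation number.

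We do not know whether a pseudo-rotation can have a shear set, and we have not been able to remove this hypothesis from (b).

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{t.sphere}]
The two periodic points are fixed; we call them the poles. Blowing them up gives a homeomorphism of the closed annulus. By Franks' theorems \cite{F1,F2}, all points of this annulus have the same irrational rotation number $\alpha$. So the derivatives at the poles are conjugate to irrational rotations. By Katok's theorem \cite{Ka}, $f$ has zero exponents.

After a smooth conjugacy, the poles are $0$ and $\infty$, and the derivatives there are rotations. We keep the word ``area'' for the invariant smooth probability measure. Identify the complement of the poles with $\C/\Lambda$ through $z\mapsto e^{2\pi z}$, where now $\Lambda=i\Z$.

A lift $F$ of $f$ satisfies $F(z)-z\to i\alpha$ at both ends. So $F-i\alpha$ induces a diffeomorphism of the sphere that is tangent to the identity at both poles, with no twist between them. It is isotopic to the identity through such diffeomorphisms. Composing this isotopy with the translations by $i\alpha t$, we see that $F=\phi_1$ for a smooth periodic vector field with
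\begin{equation}\label{e.ends}
X(t,z)=i\alpha+O(e^{-2\pi|\re z|}).
\end{equation}
All derivatives of $X$ obey the same exponential bound.

\medskip
\emph{Step 1: the constructions of Section 1 carry over.}
Let $\Omega=\R/\Z\times S^2$. The matrices $D_zX$ and $A$ extend continuously by zero to the two circles over the poles. Our coordinates are conformal, so $T_t$ grows subexponentially.

Thus Lemma~\ref{l.weight} holds. Over a pole, the contraction in its proof preserves constant functions, so its fixed point is constant there. We may therefore take $\beta$ constant near each polar circle.

Theorem~\ref{t.liouville} holds with the same proof. Here the minimal set in Lemma~\ref{l.shear} is not a polar circle, because there $A=0$ and $\xi$ turns at speed $E\beta$.

In \S\ref{ss.floer}, take $X_N$ equal to $i\alpha$ near both ends. For fixed $N$, the function $u^a-ct-a$ is bounded uniformly in $a$. By uniqueness, it does not depend on $a$ when $a$ is near one of the ends. So $h$ is a translation near each end, and it extends to a smooth diffeomorphism of $S^2$. Hence $g$ is a smooth conjugate of a rational rotation.

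The bounds of Lemma~\ref{l.bounds} are unchanged. A sequence of solutions may now escape to an end, where $\beta$ is a constant $\beta_0$. After subtracting constants, it converges to the affine function
$$
ct+\frac{c-i\alpha}{i\beta_0}\,s ,
$$
by the classical Liouville theorem. For the same reason, the corresponding functions $v$ converge to constants. We add these limits to $\cM$ and to the limit pairs, which restores compactness. Since $c\ne i\alpha$, they satisfy all the assertions made in the proof of Proposition~\ref{p.leaves}. That proof, and the proof of Lemma~\ref{l.blowup}, then apply as written.

\medskip
\emph{Step 2: smallness away from the poles.}
Choose $p_n\in i\Z$ and $q_n\ge1$ with $\eta_n=|iq_n\alpha-p_n|\to0$. We will prove that
\begin{equation}\label{e.small2}
\sup\{|u_s(\zeta)|:u\in\cM,\ \zeta\in\R^2\}\to0\quad\text{as }n\to\infty .
\end{equation}
This implies \eqref{e.small}.

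We use an argument from \cite[\S3.1]{AFLXZ}. Let $D\subset\C$ be an open disc of radius less than $1/2$ that is disjoint from $G_n(D)$. By Franks' lemma \cite{F1}, an orientation-preserving plane homeomorphism without fixed points has no periodic chain of free discs. So the integers $k$ such that $G_n^j(D)$ meets $D+ik$ for some $j\ge1$ are all nonzero and of the same sign. Each return to the projection of $D$ therefore contributes at least one turn, always in the same direction. The rotation number of $G_n$ is $\pm\eta_n$, so the frequency of returns is at most $\eta_n$. By the ergodic theorem, $\area(D)\le\eta_n$.

For $u\in\cM$, the image under $\Theta^u$ of any open disc of radius $1/2$ is disjoint from its image under $G_n$, because $\Theta^u$ is injective. Fix $L$, and consider base points $(0,t_0)$ with $t_0\in[0,1]$ and $|\re u(0,t_0)|\le L$. The area bound shows that the quantity $d$, computed at these base points, tends to zero uniformly. The first assertion of Lemma~\ref{l.blowup} holds equally at such base points. Since $\cM$ is invariant under translations in $s$ and integer translations in $t$, we conclude that
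\begin{equation}\label{e.middle}
u_s\to0\quad\text{uniformly at the points where $|\re u|\le L$.}
\end{equation}

\medskip
\emph{Step 3: smallness near the poles.}
Consider the end where $x=\re u\to-\infty$; the other one is symmetric. Rescale $s$ so that $\beta=1$ there, and put $W=u_s$. By \eqref{e.floer}, \eqref{e.var} and \eqref{e.ends},
\begin{gather*}
|\nabla x|=|W|+O(e^{2\pi x}),\qquad \Delta x=O(e^{2\pi x})\,(1+|W|),\\
(\partial_s+i\partial_t)\log W=O(e^{2\pi x}),\qquad
\Delta\log|W|=O(e^{2\pi x})\,(1+|W|+|\nabla\log W|),
\end{gather*}
with constants independent of $n$.

Let $\Psi=\log|W|+e^x$. At a local maximum of $\Psi$ we have $\nabla\log|W|=-e^x\nabla x$, and hence $|\nabla\log W|\le C(1+|W|)$. At such a point,
$$
0\ge\Delta\Psi\ge e^x|W|^2-Ce^{2\pi x}(1+|W|).
$$
Given $\delta>0$, choose $L$ so large that this inequality forces $|W|\le\delta$ when $x\le-L$.

By compactness, $\Psi$ attains its maximum over all $u\in\cM$ and all points with $-\infty\le x\le-L$. For large $n$, we have $|W|\le\delta$ at a maximum point:
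\begin{itemize}
\item if $x=-L$, by \eqref{e.middle};
\item if $x=-\infty$, because there $|W|=\eta_n/q_n$;
\item otherwise, by the choice of $L$.
\end{itemize}
Hence $|W|\le3\delta$ wherever $x\le-L$. This proves \eqref{e.small2}.

\medskip
\emph{Step 4: conclusion.}
The last part of the proof of Theorem~\ref{t.torus} now applies, with $z$ ranging over $S^2$ and with the displacement $g(z)-z$ recorded in place of $g(z)$. It gives (a) and (b), uniformly for the flat metric of $\C/\Lambda$. In the charts $e^{\pm2\pi z}$ at the poles, the derivative of $g$ is $Dg(z)$ composed on the two sides with multiplication by $e^{\pm2\pi g(z)}$ and by $e^{\mp2\pi z}$. So the same conclusions hold on the sphere.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.sphere}]
Suppose that $K$ is a shear set. Every minimal subset of $K$ is a shear set. A pole is not one, because the derivative there is conjugate to an irrational rotation. This is incompatible with the first case.

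For $x\in K$, the cones $Df^{-n}(C_{f^nx})$, $n\ge0$, are pairwise disjoint. Since $f$ preserves area, the $n$-th one has angle at least a constant times $\|Df^n\|_\infty^{-2}$. So the series $\sum\|Df^n\|_\infty^{-2}$ converges, which is incompatible with the second case.

In both cases, then, Theorem~\ref{t.sphere}(b) applies.
\end{proof}

\begin{small}
\begin{thebibliography}{AFLXZ}

\bibitem[AK]{AK} D.~Anosov, A.~Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. \emph{Trans. Moscow Math. Soc.} 23 (1970).

\bibitem[AIM]{AIM} K.~Astala, T.~Iwaniec, G.~Martin. \emph{Elliptic partial differential equations and quasiconformal mappings in the plane.} Princeton Univ. Press, 2009.

\bibitem[AFLXZ]{AFLXZ} A.~Avila, B.~Fayad, P.~Le~Calvez, D.~Xu, Z.~Zhang. On mixing diffeomorphisms of the disc. \emph{Invent. Math.} 220 (2020); arXiv:1509.06906.

\bibitem[BeN]{BeN} L.~Bers, L.~Nirenberg. On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications. In \emph{Convegno internazionale sulle equazioni lineari alle derivate parziali} (Trieste, 1954), Cremonese, 1955.

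\bibitem[BN1]{BN1} J.~Bochi, A.~Navas. Almost reduction and perturbation of matrix cocycles. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 1101--1107.

\bibitem[BN2]{BN2} J.~Bochi, A.~Navas. A geometric path from zero Lyapunov exponents to rotation cocycles. \emph{Ergodic Theory Dynam. Systems} 35 (2015), 374--402.

\bibitem[BG]{BG} C.~Bonatti, N.~Guelman. Smooth conjugacy classes of circle diffeomorphisms with irrational rotation number. \emph{Fund. Math.} 227 (2014).

\bibitem[Br]{Br} B.~Bramham. Periodic approximations of irrational pseudo-rotations using pseudoholomorphic curves. \emph{Ann. of Math.} 181 (2015); arXiv:1204.4694.

\bibitem[BZ]{BZ} B.~Bramham, Z.~Zhang. On pseudo-rotations of the annulus with generic rotation number. arXiv:2301.04486.

\bibitem[CR]{CR} E.~Chirka, J.-P.~Rosay. Remarks on the proof of a generalized Hartogs lemma. \emph{Ann. Polon. Math.} 70 (1998).

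\bibitem[FH]{FH} A.~Fathi, M.~Herman. Existence de diff\'eomorphismes minimaux. \emph{Ast\'erisque} 49 (1977).

\bibitem[F1]{F1} J.~Franks. Generalizations of the Poincar\'e--Birkhoff theorem. \emph{Ann. of Math.} 128 (1988).

\bibitem[F2]{F2} J.~Franks. Area preserving homeomorphisms of open surfaces of genus zero. \emph{New York J. Math.} 2 (1996).

\bibitem[Gr]{Gr} M.~Gromov. Pseudo holomorphic curves in symplectic manifolds. \emph{Invent. Math.} 82 (1985).

\bibitem[JN]{JN} R.~Johnson, M.~Nerurkar. Exponential dichotomy and rotation number for linear Hamiltonian systems. \emph{J. Differential Equations} 108 (1994).

\bibitem[Ka]{Ka} A.~Katok. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51 (1980).

\bibitem[L1]{L1} P.~Le~Calvez. Ensembles invariants non enlac\'es des diff\'eomorphismes du tore et de l'anneau. \emph{Invent. Math.} 155 (2004).

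\bibitem[L2]{L2} P.~Le~Calvez. A finite dimensional approach to Bramham's approximation theorem. \emph{Ann. Inst. Fourier} 66 (2016); arXiv:1307.5278.

\bibitem[MS]{MS} D.~McDuff, D.~Salamon. \emph{$J$-holomorphic curves and symplectic topology.} 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Na]{Na} A.~Navas. Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$. \emph{Compos. Math.} 150 (2014).

\end{thebibliography}
\end{small}

\end{document}
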